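\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Conf}{{\rm Conf}}
\newcommand{\Bl}{{\rm Bl}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Orb}{{\rm Orb}}

\begin{document}
\title{Generic Cremona orbits are dense in moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Coble's Cremona action on configurations of $n$ points in the complex projective plane has orbits which are dense in the classical topology, for every $n\geq 10$. There are no such orbits for $5\leq n\leq 9$. It follows that the smooth manifold underlying a rational surface of Picard number at least $11$ carries ergodic complex structures.
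\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A {\em configuration} is an ordered $n$-tuple $z=(z_1,\dots,z_n)$ of distinct points of the complex projective plane. The configurations form an open subset $\Conf_n$ of $(\PP^2)^n$. All topological terms below refer to the classical topology. Let $X_z$ be the blow-up of $\PP^2$ at the points of $z$, and set
\[
\Orb(z) \ := \ \{z'\in\Conf_n \ : \ X_{z'}\cong X_z\}.
\]
The space of isomorphism classes of these rational surfaces is obtained from $\Conf_n$ by collapsing each $\Orb(z)$ to a point.

Let $W_n$ be the Weyl group of the diagram $E_n$. It is finite for $n\leq 8$, affine for $n=9$, and a hyperbolic reflection group for $n\geq 10$. Coble defined a birational action of $W_n$ on $\Conf_n/PGL_3$, the {\em Cremona action}. It is generated by the permutations of the points and the quadratic transformation centered at $z_1,z_2,z_3$ \cite{coble}. For $z$ outside a countable union of hypersurfaces, $\Orb(z)$ is the preimage in $\Conf_n$ of the $W_n$-orbit of $z$ \cite{nagata,DO}. We settle the question of when such an orbit can be dense. For $n\leq 4$ the group $PGL_3$ already has a dense orbit.

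\begin{thm}
\label{thm-main}
If $n\geq 10$, then the configurations $z$, such that $\Orb(z)$ is dense in $\Conf_n$, form a dense $G_\delta$ subset of $\Conf_n$. If $5\leq n\leq 9$, then no $\Orb(z)$ is dense.
\end{thm}

So for $n\geq 10$ every continuous isomorphism invariant of the surfaces $X_z$ is constant. Moreover, a property of surfaces which is stable under small deformations, and holds for one $X_z$, holds on an open and dense set of configurations.

Let ${\rm Comp}(M)$ be the space of complex structures on a compact manifold $M$, with the $C^\infty$ topology. Verbitsky calls a complex structure {\em ergodic}, if its orbit under ${\rm Diff}(M)$ is dense in its connected component of ${\rm Comp}(M)$ \cite{verbitsky}.

\begin{cor}
\label{cor-ergodic}
Let $M=\CC\PP^2\,\#\,n\overline{\CC\PP}{}^2$, with $n\geq 10$. For $z$ in a dense $G_\delta$ subset of $\Conf_n$, the complex structures on $M$ isomorphic to $X_z$ are dense in ${\rm Comp}(M)$. In particular, they are ergodic.
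\end{cor}

The proof uses a dense countable union of hypersurfaces in $\Conf_n$, along which the blow-up of nine of the points has an elliptic fibration and an infinite automorphism group. These are studied in section \ref{sec-halphen}. The case $n\geq 11$ is treated in section \ref{sec-eleven}. The case $n=10$ needs a further argument, given in section \ref{sec-ten}, where the proofs of the theorem and the corollary are completed.

Verbitsky proved that very general hyperk\"{a}hler manifolds, and very general complex tori of dimension at least two, are ergodic \cite{verbitsky}. His proof rests on the Torelli theorem and on the action of an arithmetic group on a period domain, whereas a rational surface has no periods. The Cremona action has been studied algebraically by Hirschowitz \cite{hirschowitz} and by Cantat and Dolgachev \cite{CD}. To our knowledge, the existence of an orbit dense in the classical topology was open for every $n\geq 10$. Our result is one of Baire category. We do not determine whether almost every orbit is dense, with respect to Lebesgue measure.

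Several ingredients come from earlier work. The use of translations along two elliptic fibrations of a fixed surface to produce dense orbits, and the type of argument in Lemma \ref{lem-betti}, go back to Cantat \cite{cantat}; see also \cite{cantat-dujardin}. The translations in Lemma \ref{lem-nine} are those of Sakai's elliptic Painlev\'{e} equation \cite{sakai}. The last step for $n=10$ is an elementary instance of the density phenomenon for groups of holomorphic germs studied by Nakai \cite{nakai}.

\section{Density along Halphen pencils}
\label{sec-halphen}

Given a non-empty open subset $U\subset\Conf_n$, let $\U$ be the class of all surfaces isomorphic to $X_z$, for some $z\in U$. We call $\U$ an {\em open class}, for the following reason.

\begin{lem}
\label{lem-open}
In every smooth proper family of surfaces over a complex manifold, the fibers which belong to $\U$ lie over an open subset of the base.
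\end{lem}

\begin{proof}
Suppose that a fiber is isomorphic to $X_z$, with $z\in U$. Its $n$ exceptional curves deform to the nearby fibers and can be blown down simultaneously \cite{kodaira}. We get a deformation of $\PP^2$, which is locally trivial, with $n$ disjoint sections passing through the points $z_i$. So the nearby fibers are blow-ups of configurations close to $z$.
\end{proof}

In particular, the set
\[
\widehat{U} \ := \ \{z\in \Conf_n \ : \ X_z\in\U\}
\]
is open. Our task is to prove that it is dense when $n\geq 10$.

We recall some facts about del Pezzo surfaces of degree one \cite[Ch. 8]{dolgachev}. Given polynomials $a(t)$ and $b(t)$ of degrees at most $4$ and $6$, the equation
\begin{equation}
\label{eq-weierstrass}
y^2 \ = \ x^3+a(t)x+b(t)
\end{equation}
defines a sextic surface $S$ in $\PP(1,1,2,3)$. Let $A\subset\CC^{12}$ be the open set of pairs $(a,b)$, for which $S$ has at worst rational double points. We write $S\in A$, and we denote by $\widetilde{S}$ the minimal resolution of $S$. The surface $\widetilde{S}$ is obtained from $\PP^2$ by eight successive blow-ups, and its anticanonical bundle is the pull-back of $\OO_S(1)$. The smooth surfaces in $A$ are precisely the blow-ups of eight points in general position. The curves $C_t$, on which $t$ is constant, form the anticanonical pencil. It has a single base point $o$, which we take as the origin of the group law on each smooth $C_t$.

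A {\em torsion point} of $S$ will mean a point $p$ of finite order $m\geq 2$ on a smooth curve $C_t$, with $t\in\CC$. We write $t(p)$ for this value of $t$. The point $p$ continues holomorphically as a point of order $m$, when $(a,b,t)$ varies. Varying only $t$ we get the {\em torsion arc} through $p$. Set $Y_p:=\Bl_p\widetilde{S}$, and let $C\subset Y_p$ be the strict transform of $C_{t(p)}$. The following lemma describes the classical Halphen pencil of $Y_p$.

\begin{lem}
\label{lem-pencil}
Let $p$ be a torsion point of order $m$ of a surface $S\in A$.
\begin{enumerate}
\item
\label{item-fibration}
There is a relatively minimal fibration $\varphi_p:Y_p\rightarrow\PP^1$ in curves of genus one, such that $\varphi_p^*(\infty)=mC$.
\item
\label{item-family}
The function $\varphi_p$ can be chosen, locally, to depend holomorphically on the pair $(S,p)$.
\item
\label{item-nonconstant}
If $m$ does not divide $m'$, then $\varphi_p$ is non-constant on every torsion arc of order $m'$.
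\end{enumerate}
\end{lem}

\begin{proof}
(\ref{item-fibration})
The curve $C$ is anticanonical, and its normal bundle $N=\OO_C(o-p)$ has order $m$. Consider the exact sequences
\[
0\rightarrow \OO((k-1)C)\rightarrow\OO(kC)\rightarrow N^k\rightarrow 0.
\]
They show that $h^0(kC)=1$ and $h^1(kC)=0$, for $0\leq k<m$. Hence, $h^0(mC)=2$ and some section of $\OO(mC)$ has no zero on $C$. So $|mC|$ is a pencil without base points. Its fibers are connected, since no smaller multiple of $C$ moves. The canonical class has degree zero on every component of every fiber. Thus the smooth fibers have genus one, and no fiber contains a $(-1)$-curve.

(\ref{item-family})
The space $H^0(\OO(mC))$ consists of the sections of $\OO_S(m)$ vanishing to order at least $m$ at $p$. It is the kernel of a linear map, which depends holomorphically on $(S,p)$ and has constant rank. So we may take $\varphi_p=B/(t-t(p))^m$, where $B$ is a section of $\OO_S(m)$ depending holomorphically on $(S,p)$.

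(\ref{item-nonconstant})
The Zariski closure of the arc in $\Bl_o\widetilde{S}$ is an irreducible curve mapping onto the $t$-line. It meets the smooth fiber $C_{t(p)}$ at a point killed by $m'$, and hence different from $p$. The corresponding curve in $Y_p$ thus meets $C$ and is not equal to $C$. So it does not lie in a fiber of $\varphi_p$.
\end{proof}

We call a torsion point $p$ {\em good}, if $Y_p$ has an automorphism of infinite order, which preserves each fiber of $\varphi_p$ and acts by translations on the smooth ones. The main result of this section allows us to move one blown-up point along a fiber, while all the others stay in place.

\begin{prop}
\label{prop-move}
Let $p$ be a good torsion point, and let $u_1,\dots,u_r$, $r\geq 0$, be distinct points of $Y_p$ lying on smooth fibers of $\varphi_p$. There exists a dense set $G\subset\PP^1$ of regular values of $\varphi_p$, different from the values $\varphi_p(u_i)$, with the following property. If $\U$ is an open class and $\varphi_p(u)=\varphi_p(u')\in G$, then
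\[
\Bl_{u_1,\dots,u_r,u}Y_p\in\U \ \ \ \Longleftrightarrow \ \ \ \Bl_{u_1,\dots,u_r,u'}Y_p\in\U.
\]
\end{prop}

We first show that good points are plentiful, and that their translations vary with the fiber.

\begin{lem}
\label{lem-good}
If $S$ is smooth, then all but countably many points of each torsion arc are good.
\end{lem}

\begin{proof}
Let $D$ be the difference of two disjoint $(-1)$-curves on $S$. Then $D\cdot K_S=0$ and $D^2=-2$. Every curve $C_t$ is reduced and irreducible, since it has degree one with respect to the ample class $-K_S$. Suppose that $kD$, $k>0$, is trivial on infinitely many $C_t$. Then it is trivial on the generic one, and so its pull-back to $\Bl_oS$ is linearly equivalent to a multiple of a fiber. This contradicts $D^2\neq 0$. Hence, $D|_{C_t}$ has infinite order, for all but countably many $t$.

Let $p$ be a torsion point on such a curve. The class $D$ has degree zero on the fibers of $\varphi_p$. Translation by $D$ on the generic fiber extends to an automorphism of $Y_p$, by the uniqueness of the relatively minimal model. If its order were finite, then a positive multiple of $D$ would be linearly equivalent to a combination of components of fibers. Every such component, other than $C$, is disjoint from $C$, and the normal bundle of $C$ has finite order. So $D|_C$ would have finite order, a contradiction.
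\end{proof}

Let $p$ be good, with automorphism $g$, and set $F_\lambda:=\varphi_p^{-1}(\lambda)$. Over a disc of regular values choose holomorphic functions $\omega_1,\omega_2,\xi$, such that $F_\lambda$ is a torsor under $\CC/(\ZZ\omega_1(\lambda)+\ZZ\omega_2(\lambda))$ and $g$ acts on it by translation by $\xi(\lambda)$. Write
\[
\xi=\alpha\omega_1+\beta\omega_2,
\]
where $\alpha$ and $\beta$ are real valued real analytic functions.

\begin{lem}
\label{lem-betti}
The function $k\alpha+l\beta$ is non-constant, for every non-zero $(k,l)\in\ZZ^2$.
\end{lem}

\begin{proof}
Otherwise we may assume, after a change of basis of the period lattice, that $\beta$ is constant. Then $\alpha=(\xi-\beta\omega_2)/\omega_1$ is both holomorphic and real, and so it is constant as well. By analytic continuation, $g$ defines a locally constant section of the bundle of tori $H_1(F_\lambda,\RR/\ZZ)$ over the whole set of regular values. Its value at $\lambda$ is fixed by the monodromy.

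We have $H^1(Y_p,\RR)=0$. The global invariant cycle theorem \cite[Th\'{e}or\`{e}me 4.1.1]{deligne} thus shows that the monodromy fixes no non-zero vector of $H^1(F_\lambda,\RR)\cong H_1(F_\lambda,\RR)$. Its fixed subgroup in the compact torus $H_1(F_\lambda,\RR/\ZZ)$ is therefore finite. So $g$ has finite order, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-move}]
Let $K$ be the product of the translation groups of the fibers through $u_1,\dots,u_r$, and let $K_\lambda$ be the translation group of $F_\lambda$. The automorphism $g$ determines an element $(\gamma,\gamma_\lambda)$ of the compact torus $K\times K_\lambda$. The characters of $K$ take only countably many values at $\gamma$. Let $G$ be the set of regular values $\lambda$, different from the $\varphi_p(u_i)$, such that no non-trivial character of $K_\lambda$ takes one of these values at $\gamma_\lambda$. Locally, the latter condition removes countably many level sets of the functions $k\alpha+l\beta$. Hence $G$ is dense, by Lemma \ref{lem-betti} and Baire's theorem.

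Let $\lambda\in G$. A character of $K\times K_\lambda$ which is trivial on $(\gamma,\gamma_\lambda)$ is then trivial on $\{0\}\times K_\lambda$. So the closure of the subgroup generated by $(\gamma,\gamma_\lambda)$ contains $\{0\}\times K_\lambda$. Given $u,u'\in F_\lambda$, we can therefore find integers $k_j$, such that
\[
(g^{k_j}u_1,\dots,g^{k_j}u_r,g^{k_j}u') \ \longrightarrow \ (u_1,\dots,u_r,u).
\]
The blow-up of $Y_p$ at each tuple on the left is isomorphic to $\Bl_{u_1,\dots,u_r,u'}Y_p$. One implication now follows from Lemma \ref{lem-open}, and the other by symmetry.
\end{proof}

\section{Density for eleven or more points}
\label{sec-eleven}

When $n\geq 11$ there is room for two Halphen pencils, neither of which involves the last point.

\begin{lem}
\label{lem-last-point}
Assume that $n\geq 11$ and let $z\in\widehat{U}$. There exist configurations $z'\in\Conf_{n-1}$, arbitrarily close to $(z_1,\dots,z_{n-1})$, such that the set
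\[
\Omega \ := \ \{u\in\PP^2 \ : \ (z',u)\in\widehat{U}\}
\]
is dense in $\PP^2$.
\end{lem}

\begin{proof}
We make finitely many arbitrarily small perturbations of $z$ inside the open set $\widehat{U}$. First put $z_1,\dots,z_8$ in general position, and let $S\in A$ be their blow-up. We regard the other points as points of $S$. Next replace $z_9$ and $z_{10}$ by torsion points $p$ and $q$ of distinct prime orders, with $t(p)\neq t(q)$. This is possible, since the $\ell$-torsion points of an elliptic curve become dense as $\ell\rightarrow\infty$.

By Lemma \ref{lem-pencil}(\ref{item-nonconstant}), we can move $q$ along its torsion arc onto a smooth fiber of $\varphi_p$. This condition survives small motions of both points along their arcs, by Lemma \ref{lem-pencil}(\ref{item-family}). In the same way, move $p$ along its arc onto a smooth fiber of $\varphi_q$. A further small motion makes both points good, by Lemma \ref{lem-good}. Finally, move each of $z_{11},\dots,z_{n-1}$ so that it lies on a smooth fiber of both $\varphi_p$ and $\varphi_q$. Let $z'$ be the resulting configuration of $n-1$ points. The set $\Omega$ is then open and non-empty.

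Apply Proposition \ref{prop-move} to $Y_p$ and the points $q,z'_{11},\dots,z'_{n-1}$. We obtain a dense set $G_p\subset\PP^1$, such that every fiber of $\varphi_p$ over $G_p$ which meets $\Omega$ lies in $\Omega$, apart from finitely many points. Exchanging $p$ and $q$ gives a similar set $G_q$.

The map $\varphi_p$ is open, so some fiber $F$ over $G_p$ meets $\Omega$. The curve $F$ does not pass through $q$. Its image in $S$ meets the ample curve $C_{t(q)}$, necessarily away from $q$. So its strict transform in $Y_q$ meets the multiple fiber of $\varphi_q$, without lying in it. Thus $\varphi_q$ is non-constant on $F$, and $\varphi_q(\Omega)$ has finite complement in $\PP^1$. It follows that the closure of $\Omega$ contains the fibers of $\varphi_q$ over the dense set $G_q\cap\varphi_q(\Omega)$. The union of these fibers is dense.
\end{proof}

\begin{prop}
\label{prop-eleven}
If $n\geq 11$, then $\widehat{U}$ is dense in $\Conf_n$, for every non-empty open set $U$.
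\end{prop}

\begin{proof}
Let $V_1,\dots,V_n$ be non-empty open subsets of $\PP^2$. Suppose that $\widehat{U}$ contains a configuration $z$ with $z_j\in V_j$, for all $j<i$. The set $\widehat{U}$ is invariant under permutations, so Lemma \ref{lem-last-point} applies with $z_i$ as the last point. It moves $z_i$ into $V_i$, at the cost of an arbitrarily small change of the other points. By induction on $i$, the set $\widehat{U}$ meets $V_1\times\cdots\times V_n$.
\end{proof}

\section{Density for ten points}
\label{sec-ten}

For $n=10$, each point can move along only one Halphen pencil, the one defined by the other nine points. We will instead bring every open class to a single special surface $S_0\in A$, on which the problem becomes one-dimensional.

\begin{prop}
\label{prop-ten}
Any two open classes $\U$ and $\V$ of blow-ups of ten points have a member in common. Equivalently, $\widehat{U}$ is dense in $\Conf_{10}$, for every non-empty open set $U$.
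\end{prop}

The proof follows four lemmas. Let $S_0$ be the surface
\[
y^2 \ = \ x^3-tx.
\]
It has a singular point of type $A_1$ over $t=0$ and one of type $E_7$ over $t=\infty$, so it belongs to $A$. Its curves $C_t$, $t\neq 0,\infty$, are smooth with $j$-invariant $1728$.

\begin{lem}
\label{lem-nine}
Let $Y$ and $Y'$ be obtained from $\PP^2$ by nine successive blow-ups. Assume that they contain smooth anticanonical curves, which are identified with one curve $E$ of genus one, in such a way that both normal bundles become the same line bundle $N$. Assume that $N$ generates a dense subgroup of $\Pic^0(E)$. If the blow-up of $Y'$ at some point belongs to $\U$, then so does the blow-up of $Y$ at some point.
\end{lem}

\begin{proof}
Let $L$ be the lattice with orthogonal basis $e_0,\dots,e_9$, where $e_0^2=1$ and $e_i^2=-1$ for $i>0$. Set $f:=3e_0-e_1-\cdots-e_9$. Then $f^\perp=E_8(-1)\oplus\ZZ f$. Let $H$ be the complex manifold of homomorphisms $\chi:L\rightarrow\Pic(E)$ satisfying $\deg\chi(v)=v\cdot f$. Given $\chi\in H$, embed $E$ in $\PP^2$ by $\chi(e_0)$ and blow up the points $\chi(e_1),\dots,\chi(e_9)$ of the successive strict transforms of $E$. The resulting surfaces $Y_\chi$ form a smooth family, locally over $H$. Restriction of line bundles to $E$ gives $\chi,\chi'\in H$, such that $Y\cong Y_\chi$, $Y'\cong Y_{\chi'}$, and $\chi(f)=\chi'(f)=N$.

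Two operations on $H$ preserve the isomorphism class of the surface. The first adds to $\chi$ a homomorphism $v\mapsto (v\cdot f)c$, with $c\in\Pic^0(E)$. It amounts to a translation of $E$. The second is composition with an element of $W_9$. Indeed, the order of the blow-ups along $E$ is immaterial, so we need only consider the reflection in $\delta:=e_0-e_1-e_2-e_3$. If $\chi(\delta)=0$, then this reflection fixes $\chi$. Otherwise, the divisor $\chi(e_1)+\chi(e_2)+\chi(e_3)$ of $E$ is not cut out by a line, and the conics through it define a quadratic transformation which realizes the reflection.

For each $\alpha\in E_8(-1)$, the affine Weyl group $W_9$ contains an element acting on $f^\perp$ by $v\mapsto v+(v\cdot\alpha)f$. This element preserves $\chi(f)$ and adds $(v\cdot\alpha)N$ to $\chi(v)$, for $v\in E_8(-1)$. The lattice $E_8(-1)$ is unimodular and the multiples of $N$ are dense. So we can make the restriction of $\chi$ to $f^\perp$ arbitrarily close to that of $\chi'$. The first operation then achieves $\chi(e_9)=\chi'(e_9)$. As $L=f^\perp\oplus\ZZ e_9$, the surface $Y$ occurs in our family arbitrarily close to $Y'$. Now apply Lemma \ref{lem-open} to the family of one point blow-ups of the surfaces $Y_\chi$.
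\end{proof}

\begin{lem}
\label{lem-reach}
The class $\U$ contains $\Bl_{p,q}\widetilde{S}_0$, for some torsion points $p,q\in S_0$ of distinct odd prime orders, with $t(p)\neq t(q)$.
\end{lem}

\begin{proof}
The class $\U$ contains a surface $\Bl_{p',q'}S$, with $S\in A$ smooth. After a perturbation, we may assume that $b$ has a root $t'$ with $a(t')\neq 0$, and that $p'$ is a good torsion point with $t(p')\neq t'$. The curve $E:=C_{t'}$ is smooth with $j$-invariant $1728$.

By Lemma \ref{lem-open} and Proposition \ref{prop-move}, with $r=0$, there is a smooth fiber $F$ of $\varphi_{p'}$, such that $\Bl_uY_{p'}\in\U$, for all $u\in F$. The curve $E$ meets the multiple fiber at $o$, so it also meets $F$, at a point other than $o$. We may thus assume that $q'$ lies on $E$. Moving $q'$ slightly along $E$, we arrange that $N:=\OO_E(o-q')$ generates a dense subgroup of $\Pic^0(E)$.

Identify the elliptic curve $E$ with $C_1\subset S_0$, and let $p\in C_1$ correspond to $q'$. Lemma \ref{lem-nine} applies to $Y:=\Bl_p\widetilde{S}_0$ and $Y':=\Bl_{q'}S$. Hence, $\Bl_qY\in\U$, for some $q\in Y$. A small perturbation of $p$ and $q$ gives the required torsion points.
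\end{proof}

Let $Z$ be the set of triples $(S,p,q)$, where $S\in A$ and $p,q$ are torsion points of $S$ with $t(p)\neq t(q)$. It is a complex manifold, on each component of which the orders of $p$ and $q$ are constant, with local coordinates $(a,b,t(p),t(q))$. Set
\[
Z(\U) \ := \ \{(S,p,q)\in Z \ : \ \Bl_{p,q}\widetilde{S}\in\U\}.
\]
This set is open. Indeed, locally over $Z$ the surfaces $S$ admit a simultaneous minimal resolution after a finite surjective base change \cite[Theorem 4.28]{KM}. Resolving the new base, we get a proper surjective map from a manifold, on which the preimage of $Z(\U)$ is open by Lemma \ref{lem-open}. A proper surjective map is a quotient map.

Let $Z^+(\U)$ be the interior of the closure of $Z(\U)$. If $Z^+(\U)$ meets $Z^+(\V)$, then $Z(\U)$ meets $Z(\V)$, since both are open and dense in a neighborhood of a common point. Passing to $Z^+(\U)$ lets us move points along the Halphen pencils of $S_0$, although Lemma \ref{lem-good} does not apply to this singular surface.

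\begin{lem}
\label{lem-transfer}
Let $\xi=(S,p,q)$ and $\xi'=(S,p,q')$ be points of $Z$, such that $\varphi_p(q)=\varphi_p(q')$. Assume that $\varphi_p$ is non-constant on the torsion arcs through $q$ and through $q'$. Then $\xi$ belongs to $Z^+(\U)$, if and only if $\xi'$ does.
\end{lem}

\begin{proof}
Let $B$ be a small neighborhood of $(S,p)$ in the manifold of pairs $(S_1,p_1)$, where $S_1\in A$ and $p_1$ is a torsion point. By Lemma \ref{lem-pencil}(\ref{item-family}), the formula
\[
\Phi(S_1,p_1,q_1) \ := \ (S_1,p_1,\varphi_{p_1}(q_1))
\]
defines a holomorphic map to $B\times\CC$, near $\xi$ and near $\xi'$. In local coordinates, it replaces $t(q_1)$ by a function which is non-constant in $t(q_1)$, and keeps the other coordinates. So $\Phi$ is open near both points.

Let $\Gamma\subset B\times\CC$ consist of the triples $(S_1,p_1,\lambda)$, where $p_1$ is good and $\lambda$ belongs to the set $G$ of Proposition \ref{prop-move}, for $r=0$. The set $\Gamma$ is dense, by Lemma \ref{lem-good}, since the smooth surfaces are dense in $A$.

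Assume that $Z(\U)$ is dense in a small open neighborhood $O$ of $\xi$. Let $O'$ be any non-empty open set, so close to $\xi'$ that $\Phi(O')\subset\Phi(O)$. The open set $O\cap Z(\U)\cap\Phi^{-1}(\Phi(O'))$ is non-empty, so its image meets $\Gamma$. We obtain a point of $Z(\U)$ and a point of $O'$ with the same image in $\Gamma$. The latter point belongs to $Z(\U)$, by Proposition \ref{prop-move}. Hence, $Z(\U)$ is dense near $\xi'$. The converse is symmetric.
\end{proof}

The set $Z^+(\U)$ is invariant under the exchange of $p$ and $q$. It is also invariant under the changes of coordinates
\begin{equation}
\label{eq-scaling}
(t,x,y) \ \mapsto \ (c^4t,c^2x,c^3y), \ \ \ c\in\CC^*.
\end{equation}
These act on $A$ and on $Z$, and they map $S_0$ to itself. Consider the curve $T\subset S_0$ formed by the following points of order two:
\[
P(s) \ := \ (t,x,y) \ = \ (s^2,s,0), \ \ \ s\in\CC^*.
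\]
The scaling (\ref{eq-scaling}) multiplies $s$ by $c^2$. So whether $(S_0,P(s),P(s'))$ belongs to $Z^+(\U)$ depends only on
\[
w \ := \ \frac{s}{s+s'} \ \in \ \CC\setminus\{0,\tfrac{1}{2},1\}.
\]
Let $\Omega(\U)$ be the open set of values of $w$ for which it does. Set $\zeta:=e^{2\pi i/5}$.

\begin{lem}
\label{lem-germs}
\begin{enumerate}
\item
\label{item-nonempty}
The set $\Omega(\U)$ is non-empty.
\item
\label{item-translation}
If $w\notin\frac{1}{2}\ZZ$, then $w\in\Omega(\U)$, if and only if $w+1\in\Omega(\U)$.
\item
\label{item-rotation}
There is a holomorphic germ $\rho(w)=\zeta w+O(1)$ at $w=\infty$, independent of $\U$, such that for large $|w|$ we have $w\in\Omega(\U)$, if and only if $\rho(w)\in\Omega(\U)$.
\end{enumerate}
\end{lem}

\begin{proof}
We first compute the pencil at $P(1)$. Near this point, $x-1$ and $y$ are local coordinates on $S_0$, and $t=x^2-y^2/x$. The section
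\[
2x-t-1 \ = \ -(x-1)^2+y^2/x
\]
of $\OO_{S_0}(2)$ thus vanishes to order two at $P(1)$. So we may take
\begin{equation}
\label{eq-explicit}
\varphi_{P(1)}=\frac{2x-t-1}{(t-1)^2}, \ \ \ \mbox{and then} \ \ \ \varphi_{P(1)}(P(s))=-\frac{1}{(s+1)^2}.
\end{equation}
By scaling, $\varphi_{q}$ is non-constant on $T$, for every $q\in T$.

(\ref{item-nonempty})
Start with the triple $(S_0,p,q)\in Z^+(\U)$ given by Lemma \ref{lem-reach}. The function $\varphi_p$ is non-constant on the arc through $q$ and on $T$, by Lemma \ref{lem-pencil}(\ref{item-nonconstant}). It is a rational function on $T$, so it takes there all but finitely many values. After moving $q$ slightly along its arc, we thus have $\varphi_p(q)=\varphi_p(q')$, for some $q'\in T$ with $t(q')\neq t(p)$. Lemma \ref{lem-transfer} shows that $(S_0,p,q')$ belongs to $Z^+(\U)$.

The function $\varphi_{q'}$ is non-constant on $T$, and also on the arc through $p$, since the order of $p$ is odd. Repeating the argument with the two points exchanged, we replace $p$ by a point of $T$ as well.

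(\ref{item-translation})
Equation (\ref{eq-explicit}) and Lemma \ref{lem-transfer} allow us to replace $(P(1),P(s'))$ by $(P(1),P(-2-s'))$. This changes $w$ to $-w$. The exchange of the two points changes $w$ to $1-w$. The composition is $w\mapsto w+1$.

(\ref{item-rotation})
For $t$ near $1$, set $P^\pm(t):=P(\pm\sqrt{t})$. Choose a point $Q(1)\in C_1$ of order five, and let $Q(t)\in C_t$ be its torsion arc. Each of these three arcs is preserved by the scalings (\ref{eq-scaling}) with $c$ near $1$.

By Lemma \ref{lem-pencil}(\ref{item-fibration}), the functions $\varphi_{P(1)}(P^-(t))$ and $\varphi_{P(1)}(Q(t))$ both have a pole of order exactly two at $t=1$. So there is an invertible germ $\gamma$, fixing $1$, such that
\[
\varphi_{P(1)}(P^-(t)) \ = \ \varphi_{P(1)}(Q(\gamma(t))).
\]
Set $\kappa:=1/\gamma$, which is again an invertible germ fixing $1$. For $t\neq 1$ near $1$, Lemma \ref{lem-transfer} and a scaling give
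\begin{align*}
(S_0,P(1),P^-(t))\in Z^+(\U) \ & \Longleftrightarrow \ (S_0,P(1),Q(\gamma(t)))\in Z^+(\U)
\\
& \Longleftrightarrow \ (S_0,P^+(\kappa(t)),Q(1))\in Z^+(\U).
\end{align*}

The function $\varphi_{Q(1)}(P^+(t))$ has a pole of order exactly five at $t=1$. It is therefore invariant under a germ $\sigma$ fixing $1$, with $\sigma'(1)=\zeta^{-1}$. By Lemma \ref{lem-transfer}, the condition $(S_0,P^+(t),Q(1))\in Z^+(\U)$ is invariant under $\sigma$. Hence, the condition $(S_0,P(1),P^-(t))\in Z^+(\U)$ is invariant under the conjugate germ $\kappa^{-1}\circ\sigma\circ\kappa$. This triple corresponds to $w=1/(1-\sqrt{t})$. In the coordinate $w$, the conjugate germ has the form $\zeta w+O(1)$, and we take it as $\rho$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-ten}]
Let $h(w):=w+1$. Every element of the group of germs at $\infty$ generated by $h$ and $\rho$ preserves $\Omega(\U)$ in some neighborhood of $\infty$, by Lemma \ref{lem-germs}. We have
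\[
\rho^k\circ h\circ\rho^{-k}(w) \ = \ w+\zeta^k+O(1/w).
\]
So for every $\tau\in\ZZ[\zeta]$, this group contains a germ $h_\tau(w)=w+\tau+O(1/w)$. Note that $\ZZ[\zeta]$ is dense in $\CC$.

Choose open discs $D\subset\Omega(\U)$ and $D'\subset\Omega(\V)$, disjoint from the real axis. Then $D+k\subset\Omega(\U)$ and $D'+k\subset\Omega(\V)$, for all integers $k$, by Lemma \ref{lem-germs}(\ref{item-translation}). Fix $w\in D$ and $\tau\in\ZZ[\zeta]$, such that $w+\tau\in D'$. For large $k$, the point
\[
h_\tau(w+k) \ = \ w+\tau+k+O(1/k)
\]
lies both in $\Omega(\U)$ and in $D'+k$. Hence, $Z^+(\U)$ meets $Z^+(\V)$, and so $\U$ meets $\V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $n\geq 10$, and let $\{U_i\}$ be a countable basis of non-empty open subsets of $\Conf_n$. The set $\Orb(z)$ is dense, if and only if $z$ belongs to every $\widehat{U}_i$. Each $\widehat{U}_i$ is open by Lemma \ref{lem-open}, and dense by Propositions \ref{prop-eleven} and \ref{prop-ten}. Baire's theorem gives the first statement.

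If $5\leq n\leq 8$, then $X_z$ has only finitely many $(-1)$-curves. So $\Orb(z)$ is a finite union of $PGL_3$-orbits, each of dimension at most $8<2n$. For $n=9$, consider the open set of configurations which lie on a unique cubic, and for which this cubic is smooth. It is a union of sets $\Orb(z)$, since the cubic is the unique anticanonical curve of $X_z$. On it, the $j$-invariant of the cubic is a non-constant continuous function, which is constant on each $\Orb(z)$. So no $\Orb(z)$ is dense.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-ergodic}]
Assume that $\Orb(z)$ is dense, and let $J\in{\rm Comp}(M)$. The surface $(M,J)$ is rational \cite{FQ}. So it is obtained from a Hirzebruch surface by $n-1$ successive blow-ups. That Hirzebruch surface has arbitrarily small deformations isomorphic to $\mathbb{F}_0$ or $\mathbb{F}_1$, and the centers of the blow-ups extend to local sections. We get small deformations of $(M,J)$, which are successive blow-ups of $\PP^2$. A second small deformation makes the $n$ centers distinct points of $\PP^2$, and a third moves them into $\Orb(z)$. Each of these families is locally trivial as a family of smooth manifolds, by Ehresmann's theorem. Hence, every neighborhood of $J$ in ${\rm Comp}(M)$ contains a complex structure isomorphic to $X_z$.
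\end{proof}

\begin{thebibliography}{CDu}

\bibitem[Ca]{cantat}
S. Cantat, {\em Sur la dynamique du groupe d'automorphismes des surfaces $K3$}, Transform. Groups 6 (2001), 201--214.

\bibitem[CDo]{CD}
S. Cantat and I. Dolgachev, {\em Rational surfaces with a large group of automorphisms}, J. Amer. Math. Soc. 25 (2012), 863--905.

\bibitem[CDu]{cantat-dujardin}
S. Cantat and R. Dujardin, {\em Invariant measures for large automorphism groups of projective surfaces}, arXiv:2110.04213.

\bibitem[Co]{coble}
A. B. Coble, {\em Algebraic geometry and theta functions}, Amer. Math. Soc. Colloq. Publ. 10, 1929.

\bibitem[De]{deligne}
P. Deligne, {\em Th\'{e}orie de Hodge II}, Publ. Math. IH\'{E}S 40 (1971), 5--57.

\bibitem[Do]{dolgachev}
I. Dolgachev, {\em Classical algebraic geometry: a modern view}, Cambridge Univ. Press, 2012.

\bibitem[DO]{DO}
I. Dolgachev and D. Ortland, {\em Point sets in projective spaces and theta functions}, Ast\'{e}risque 165 (1988).

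\bibitem[FQ]{FQ}
R. Friedman and Z. Qin, {\em On complex surfaces diffeomorphic to rational surfaces}, Invent. Math. 120 (1995), 81--117.

\bibitem[H]{hirschowitz}
A. Hirschowitz, {\em Sym\'{e}tries des surfaces rationnelles g\'{e}n\'{e}riques}, Math. Ann. 281 (1988), 255--261.

\bibitem[K]{kodaira}
K. Kodaira, {\em On stability of compact submanifolds of complex manifolds}, Amer. J. Math. 85 (1963), 79--94.

\bibitem[KM]{KM}
J. Koll\'{a}r and S. Mori, {\em Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[Nag]{nagata}
M. Nagata, {\em On rational surfaces II}, Mem. Coll. Sci. Univ. Kyoto Ser. A Math. 33 (1960), 271--293.

\bibitem[Nak]{nakai}
I. Nakai, {\em Separatrices for non solvable dynamics on $\CC,0$}, Ann. Inst. Fourier 44 (1994), 569--599.

\bibitem[S]{sakai}
H. Sakai, {\em Rational surfaces associated with affine root systems and geometry of the Painlev\'{e} equations}, Comm. Math. Phys. 220 (2001), 165--229.

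\bibitem[V]{verbitsky}
M. Verbitsky, {\em Ergodic complex structures on hyperk\"{a}hler manifolds}, Acta Math. 215 (2015), 161--182; erratum, arXiv:1708.05802.

\end{thebibliography}

\end{document}
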